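# Superdiffusion and its crossover to ballistic transport in the one-dimensional Hubbard model at all nonzero temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional Hubbard model is superdiffusive with dynamical exponent $z=3/2$ at every nonzero temperature and for every interaction $U\neq0$. The result holds for spin at zero field and any filling, and for charge at half filling and any field. We also determine how a small field $h$ restores ballistic transport. The variance of the spin profile is $(t^{4/3}+h^2t^2)\,t^{o(1)}$, uniformly in $h$, so the crossover occurs at $t\sim|h|^{-3}$. The Drude weight is $|h|^{2+o(1)}$. The proof starts from the Hamiltonian and assumes neither generalized hydrodynamics nor the string hypothesis. It rests on a commuting family of unitary circuits, each of which carries a Kondo impurity of spin $s$ through the chain. In any zero-field thermal state, such an impurity forgets its initial condition over a distance of order $s^2$, up to a logarithm.

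## I. Introduction

The Hubbard chain is the standard model of interacting electrons in one dimension. Its spectrum and thermodynamics are accessible by the Bethe ansatz [1], but its finite-temperature dynamics is much harder to extract. Most of what is known about it comes from numerics and from generalized hydrodynamics (GHD).

These methods show that integrable chains with a non-Abelian symmetry are superdiffusive. The scaling $x\sim t^{2/3}$ was found numerically in the Heisenberg chain [2], explained by the kinetics of large bound states [3], and observed in experiments [4]. For the Hubbard model, Ilievski *et al.* [5] used the thermodynamic Bethe ansatz to show that the diffusion constants diverge. Fava *et al.* [6] then gave kinetic, semiclassical and numerical arguments for $z=3/2$ at zero field and at half filling; see also Ref. [7]. Following work on the Heisenberg chain [8], they predicted that a small field gives a Drude weight of order $h^2|\log h|$ and a crossover at $t\sim h^{-3}$. Bounds obtained without GHD include Prosen's lower bound on the high-temperature diffusion constants [9] and Bethe ansatz estimates of the Drude weight at half filling [10].

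Recently the exponent has been derived microscopically for spin chains at *infinite* temperature. Takasan [11] proved that the variance of the spin profile of the Heisenberg chain grows as $t^{4/3+o(1)}$, and obtained the crossover in the anisotropy. He also describes related derivations [12], two of which report the prefactor.

Here we prove the exponents predicted in Ref. [6], for the Hubbard model and at all nonzero temperatures. We follow the outline of Refs. [11,12]: the current is averaged over its images under auxiliary spins of several sizes, and is then tested against a nearly conserved quadratic operator. Three further ingredients are needed. The first is an explicit unitary circuit for the Hubbard chain with an auxiliary spin of any size. The second is a set of locality and decorrelation estimates that hold in correlated thermal states. The third is a test operator whose overlap with the current cannot vanish at any temperature or filling. We build it from the Yangian generator [13], and show that the overlap is twice an edge susceptibility, which is always positive.

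The paper is organized as follows. Section II states the result and collects the properties of thermal states that we use. Section III constructs the circuits. Section IV bounds the Drude weight from below, and Section V treats superdiffusion and completes the proof. We conclude in Section VI. Four appendices contain the technical parts: commutativity (A), large-spin expansions (B), loss of memory (C), and decorrelation of the current (D).

## II. One-dimensional Hubbard model: overview and main result

### A. Model and symmetries

Up to a constant, the Hubbard Hamiltonian with unit hopping is

$$H=\sum_x\Big(k_x-\frac U2P_x\Big),\qquad k_x=-\sum_{\alpha=\uparrow,\downarrow}\big(c^\dagger_{x+1,\alpha}c_{x,\alpha}+\text{h.c.}\big),\tag{1}$$

where $P_x$ projects onto single occupancy of site $x$. We write $\mathcal LA=i[H,A]$. The electron spin $\mathbf S_x$ obeys

$$\mathcal L\mathbf S_x=\mathbf j_{x-1}-\mathbf j_x,\qquad \mathbf j_x=i[k_x,\mathbf S_{x+1}].$$

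Let $\omega_h$ be the infinite-volume state with weight $\exp(-\beta H+\mu\hat N+hS^z)$, where $\hat N$ is the electron number. [We absorb $\beta$ into $\mu$ and $h$, so that $\beta=0$ is included.] The zero-field state $\omega=\omega_0$ is invariant under spin rotations, reflections and time reversal.

A semicolon denotes a connected correlator. We study

$$M(t)=\sum_xx^2\,[C(x,t)-C(x,0)],\qquad C(x,t)=\operatorname{Re}\,\omega_h\big(S^z_x(t);S^z_0\big).$$

For translation-invariant sums $A=\sum_xA_x$, define $\langle A,B\rangle_e=\sum_x\omega_h(A_0^\dagger;B_x)$. With $J=\sum_xj^z_x$, the continuity equation gives

$$M(t)=\Big\|\int_0^tJ(t')\,dt'\Big\|_e^2.\tag{2}$$

The Drude weight is $D=\lim_{t\to\infty}M(t)/t^2$. By the spectral theorem, $M(t)\ge Dt^2$ for all $t$.

**Theorem.** *Fix $U\ne0$, $0\le\beta<\infty$ and $\mu\in\mathbb R$. There is $h_*>0$ with the following property. For every $\epsilon\in(0,1)$ there are $c,C,t_*>0$ such that, for all $|h|\le h_*$ and $t\ge t_*$,*

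$$c\,t^{-\epsilon}\big(t^{4/3}+h^2t^2\big)\le M(t)\le C\,t^{\epsilon}\big(t^{4/3}+h^2t^2\big),\tag{3}$$

$$c\,h^2\le D\le C\,|h|^{2-\epsilon}.\tag{4}$$

The transformation $c_{x,\downarrow}\mapsto(-1)^xc^\dagger_{x,\downarrow}$ exchanges spin with charge, $U$ with $-U$, and $h$ with $2\mu$. The theorem therefore holds for charge as well, at any $h$ and small $\mu$. At the $SO(4)$ point both spin and charge have $z=3/2$.

### B. Thermal states

A Jordan–Wigner transformation turns (1) into a nearest-neighbor chain of four-state sites. Local observables are understood to conserve $\hat N$. We write $\langle A,B\rangle=\omega(A^\dagger B)$, with norm $\|A\|$ and completion $\mathcal H$. The operator norm is $\|A\|_\infty$. Constants may depend on $U,\beta,\mu$ and on any fixed exponents.

We use the following properties of one-dimensional Gibbs states.

**(i) Mixing** [14,15]. If $A$ and $B$ lie on opposite sides of a gap of $d$ sites, then
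$$|\omega_h(A;B)|\le Ce^{-cd}\|A\|_\infty\|B\|_\infty.$$
This holds uniformly for small $h$, and also on open chains with bounded boundary terms. In the bulk of such chains the state converges to $\omega_h$. The free energy and local expectation values are analytic in $h$. Moreover, the restriction of $\omega$ to the two sides of the gap lies between $(1\pm Ce^{-cd})\,\omega\otimes\omega$ in the operator order.

**(ii) Local perturbations** [14]. For bounded finite-range interactions, evolution over a bounded imaginary time maps a local operator to a bounded operator whose tails decay faster than exponentially. The bounds do not depend on the dimension of the sites. This has two consequences. If two Hamiltonians differ by a bounded number of local terms, each Gibbs state is at most a constant times the other. Also, $\|AB\|\le C\|A\|\,\|B\|_\infty$ if $B$ acts on a bounded number of sites.

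**(iii) Small fields.** Let $A\ge0$ be supported on an interval $I$. For $\lambda,q>0$ and $(q+1)|h|\le1$,

$$\omega_h(A)\le C\lambda\,\omega(A)+C\lambda^{-q}e^{C(q+1)^2h^2|I|}\|A\|_\infty.\tag{5}$$

To see this, use (ii) to pass to the Gibbs states of $I$, and insert $e^{hS^z}\le\lambda+\lambda^{-q}e^{(q+1)hS^z}$. The zero-field average of $e^{uS^z}$ lies between $1$ and $Ce^{Cu^2|I|}$, because the free energy is smooth and even in the field.

We also need two susceptibilities to be positive. At $h=0$, let $\chi=\sum_xC(x,0)$. Let $\chi_{\rm edge}$ be the thermal average of $S^z_1\sum_xS^z_x$ on the open chain $[1,L]$.

**Lemma 1.** *$\chi\ge c$ and $\chi_{\rm edge}\ge c$, with $c>0$ independent of $L$.*

*Proof.* We use the loop representation of Aizenman and Lieb [16]. Expand the Gibbs weight in the hopping. On an open chain every history has nonnegative weight.

A hop either moves a singly occupied site, keeping its spin, or creates or removes two adjacent ones with opposite spins. The singly occupied sites therefore trace disjoint closed curves on the space-time cylinder. Orient each curve upward where its spin is up. Reversing one curve preserves the weight, and $S^z$ is half the sum of the winding numbers.

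Each winding number is $0$ or $\pm1$. A winding curve separates the two ends of the cylinder, so its leftmost crossing of a time slice has the sign of its winding. Hence $4\chi_{\rm edge}$ is the probability that site 1 lies on a winding curve at time zero. Similarly, $4\chi$ is the density of winding curves.

Finally, a given site is singly occupied and takes part in no hop with probability at least $e^{-4\beta}p_1$. Here $p_1>0$ is the single occupancy of an isolated site, and we used $\|k_x\|_\infty=2$. ∎

## III. Auxiliary-spin circuits

### A. Transporting a Kondo impurity

Introduce an auxiliary spin $\boldsymbol\sigma$ of size $s$, and set $\kappa=s+\frac12$ and $\mathbf n=\boldsymbol\sigma/\kappa$. The operator $K_x=2\boldsymbol\sigma\cdot\mathbf S_x+\frac12P_x$ satisfies $K_x^2=\kappa^2P_x$. Define the gates

$$G_x=e^{i\varphi K_x/\kappa},\qquad B_x=e^{i\vartheta k_x},\qquad \sin\varphi=-\kappa U\frac{\sin\vartheta}{\cos^2\vartheta}.\tag{6}$$

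For $U\neq0$ the last relation fixes $\vartheta\in(-\frac\pi2,\frac\pi2)$ as an analytic function of $\varphi$, with $\vartheta=O(1/\kappa)$. On an open chain $[a,b]$, let

$$W_x=G_xB_{x-1}G_{x-1}\cdots B_aG_a,\qquad W=W_b.$$

The gates conserve $\hat N$ and the total spin. [For $s=0$ they have the form of Shastry's Lax operator [17]. Lax operators with larger auxiliary spaces appear in Ref. [18]. We verify directly the properties we need.]

**Proposition 1.** *Let $\xi=\tan\vartheta$. Then $W(H+V^{\rm in})W^\dagger=H+V^{\rm out}$, where*

$$V^{\rm in}=(\cos\vartheta-1)k_a+2U\xi^2K_a,\qquad V^{\rm out}=(\cos\vartheta-1)k_{b-1}+2U\xi^2K_b.$$

*Proof.* We show by induction that

$$W_x(H+V^{\rm in})W_x^\dagger=H+(\cos\vartheta-1)k_{x-1}+\big(\cos\vartheta\,G_xk_xG_x^\dagger-k_x\big)+\nu_x+2U\xi^2K_x,\tag{7}$$

where $\nu_x=i\sin\vartheta\sum_\alpha(c^\dagger_{x-1,\alpha}c_{x+1,\alpha}-\text{h.c.})$. Terms that involve a missing site are dropped. The case $x=a$ is immediate.

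The gate $B_x$ rotates the fermions linearly, $B_xc_xB_x^\dagger=\cos\vartheta\,c_x+i\sin\vartheta\,c_{x+1}$. Therefore

$$B_x(\cos\vartheta\,k_{x-1}+\nu_x)B_x^\dagger=k_{x-1},\qquad B_xk_{x+1}B_x^\dagger=\cos\vartheta\,k_{x+1}+\nu_{x+1}.$$

Label the sites $x,x+1$ as $1,2$, and put $P_+=(P_1+P_2)/2$. It remains to check that

$$B\big[\cos\vartheta\,G_1kG_1^\dagger+2U\xi^2K_1-UP_+\big]B^\dagger=\cos\vartheta\,G_2^\dagger kG_2+2U\xi^2K_2-UP_+.$$

Let $\mathcal D=i[k,\cdot\,]$. A hop changes $K_1/\kappa$ by $\pm1$, so $G_1kG_1^\dagger=\cos\varphi\,k-\kappa^{-1}\sin\varphi\,\mathcal DK_1$, and similarly for site 2. By (6), the required identity becomes

$$e^{\vartheta\mathcal D}\big[\xi\mathcal DK_1+2\xi^2K_1-P_+\big]=-\xi\mathcal DK_2+2\xi^2K_2-P_+.\tag{8}$$

Write $K_{1,2}=\boldsymbol\sigma\cdot(\mathbf S_1+\mathbf S_2)+\frac12P_+\pm K_-$. The first term commutes with $k$.

The term $K_-$ satisfies $\mathcal D^2K_-=-4K_-$. Indeed, $\mathbf S_1-\mathbf S_2$ is a one-body operator, and $P_1-P_2$ acts only in the odd-particle sectors, where $k^2=1$ and $k$ anticommutes with it. Setting $\mathcal D=2i$ in this part of (8) gives $e^{2i\vartheta}(i+\xi)=i-\xi$, which is true.

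The only part of $P_+$ that does not commute with $k$ lies in the two-state space of the singlet and the symmetric doublon. There $k$ has eigenvalues $\pm2$. Setting $\mathcal D=4i$ gives $e^{4i\vartheta}(\xi+i)^2=(\xi-i)^2$, which is also true. The opposite frequencies give the complex conjugate identities. ∎

### B. Action on local observables

In this subsection $h=0$, $\varphi=\pm\pi/3$, and $\kappa$ is large. A quantity is *negligible* if it is smaller than every power of $\kappa$.

We write $Q(x)=W_x^\dagger QW_x$ and call this $Q$ *in frame $x$*. Electron operators without an argument are *inputs*. An input on sites $>x$ is unchanged in frame $x$. The auxiliary spin together with site $x$ is the *memory at $x$*.

We extend $\omega$ to auxiliary spaces by the normalized trace, and let $\rho$ be the Gibbs state of $H+V^{\rm in}$. The local terms in (7) are bounded uniformly in $\kappa$. By (ii), $\rho$ is therefore within constant factors of $\omega$ in every frame.

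**Lemma 2** (loss of memory). *If $Q$ acts on the memory at $x$ and $Y$ on the memory at $a$, then*

$$\|[Q(x),Y]\|\le\kappa^Ce^{-c(x-a)/\kappa^2}\|Q\|_\infty\|Y\|_\infty.$$

The proof is in Appendix C.

Let $A$ act on $\boldsymbol\sigma$ and on finitely many sites $\ge x$. Define $A^{(y)}$ by conjugating $A$ with the circuit started at $y$, and then taking the normalized trace over the memory at $y$. Then $\|A^{(y)}\|_\infty\le\|A\|_\infty$. The support of $A^{(y)}$ begins after $y$ and ends at most one site to the right of that of $A$. We claim that

$$\|W^\dagger AW-A^{(y)}\|\le\kappa^Ce^{-c(x-y)/\kappa^2}\|A\|_\infty\qquad(a\le y\le x).\tag{9}$$

For $y=a$, write $W^\dagger AW$ as a sum of at most $\kappa^C$ products $A_iQ_i(x)$, with $A_i$ inputs on sites $>x$. The partial trace is an average over conjugations by unitaries $Y$ on the memory, so Lemma 2 applies. Starting the circuit further left leaves $A^{(y)}$ unchanged and alters norms by at most a constant factor. The same argument applies to $A(x)$.

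Hence $\Lambda A=\lim_{y\to-\infty}A^{(y)}$ exists in $\mathcal H$ for every local observable. Up to a negligible error, $\Lambda$ extends supports by $\kappa^2\log^2\kappa$ sites and does not increase operator norms.

**Proposition 2.** *$\Lambda$ extends to a unitary on $\mathcal H$. It commutes with translations, spin rotations, $\mathcal L$, and the maps $\Lambda$ of other sizes. Its inverse has the mirror-image locality properties. Moreover,*

$$\Lambda\mathbf j_0=\mathbf j_0+\mathcal L\mathbf N,\qquad \mathbf N=\lim_{a\to-\infty}(\boldsymbol\sigma+\mathbf S_1)(1)-\mathbf S_1,\qquad\|\mathbf N\|\le C\kappa.\tag{10}$$

*Proof.* As both ends recede, $\rho$ and $W\rho W^\dagger$ converge locally to $\omega$. Together with (9), this shows that $\Lambda$ is an isometry with adjoint $A\mapsto\lim WAW^\dagger$. The circuit $W^\dagger$ is the mirror image of $W$ with both angles reversed. So the adjoint is an isometry too.

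Proposition 1 gives $\langle A',\Lambda\mathcal LA\rangle=-\langle\mathcal LA',\Lambda A\rangle$ for local $A,A'$. Local observables form a core for $\mathcal L$, so $\Lambda$ commutes with $\mathcal L$. Translations and rotations commute with $\Lambda$ by construction. Different sizes are treated in Appendix A.

Finally, spin conservation gives
$$W^\dagger\sum_{x\le0}\mathbf S_xW=\boldsymbol\sigma+\sum_{x\le0}\mathbf S_x-\big[(\boldsymbol\sigma+\mathbf S_1)(1)-\mathbf S_1\big].$$
Commuting this with $H+V^{\rm in}$ and taking the limit yields (10). ∎

Thus $\Lambda$ changes the current only by a time derivative. It also rotates the current through $2\pi/3$ about the fluctuating axis $\mathbf n$. The next two lemmas, proved in Appendix D, quantify the resulting loss of correlation.

**Lemma 3.** *Let $0\le m\le\kappa$ and $w=m+\lceil\log^2\kappa\rceil$. If $Y$ is supported on sites $\le-3w$, then*
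$$|\langle Y,\Lambda^mj^z_0\rangle|\le Cw^5\kappa^{-2}\|Y\|.$$

**Lemma 4.** *Fix $0<\alpha<\frac12$ and $p>0$, and let $r=\kappa^{2-2\alpha}$. There is $m_0$, independent of $\kappa$, such that for large $\kappa$, for $m_0\le m\le r/2$, and for local $Y$ supported on sites $\ge-r$,*
$$|\langle Y,\Lambda^mj^z_0\rangle|\le\kappa^{-p}\|Y\|_\infty.$$

## IV. Ballistic transport and Drude weights at small field

We first prove $D\ge ch^2$. We use a Mazur bound [19] with a quasilocal charge, as is done for the Heisenberg chain [20]. In this section $\kappa$ is a large constant, independent of $h$.

On the chain $[1,L]$, let $\rho_h$ be the Gibbs state of $H+V^{\rm in}$, with the field acting on $\sigma^z+S^z$. Define $Q=iW^\dagger\partial_\varphi W$ at $\varphi=\pi/3$. Differentiating Proposition 1 gives

$$i[H+V^{\rm in},Q]=W^\dagger(\partial_\varphi V^{\rm out})W-\partial_\varphi V^{\rm in}.\tag{11}$$

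The right side is bounded uniformly in $L$.

The operator $Q$ is a sum of multiples of $K_x(x)$ and $k_x(x)$. By (9), these terms and $W^\dagger(\partial_\varphi V^{\rm out})W$ are exponentially localized in $\omega$. By (ii) and by (5) with $q=1$, they remain so in $\rho_h$ for small $h$. Hence $\rho_h(Q;Q)\le CL$.

The total current is the time derivative of $\sigma^z+\sum_xxS^z_x$, up to a boundary term. Move this derivative onto $Q$ and use (11). The left end contributes $O(1)$, and near the right end the weight $x$ may be replaced by $L$. We obtain

$$\rho_h(Q;J)=-Lq(h)+o(L),\qquad q(h)=\partial_h\,\rho^{\rm out}_h(\partial_\varphi V^{\rm out}),$$

where $\rho_h^{\rm out}=W\rho_hW^\dagger$. By (11), evolving $J$ for a fixed time changes this overlap by only $O(\sqrt L)$. The Cauchy–Schwarz inequality therefore gives

$$M(t)\ge c\,t^2\liminf_{L\to\infty}q(h)^2.\tag{12}$$

The function $q$ is odd, and by (i) its second derivative is bounded uniformly in $L$. So it suffices to bound $|q'(0)|$ from below. We have

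$$\partial_\varphi V^{\rm out}=(\partial_\varphi\vartheta)\sin\vartheta\,\Big(\frac{4U}{\cos^3\vartheta}K_L-k_{L-1}\Big).$$

Let $\bar\rho_h$ be the Gibbs state with $V^{\rm out}$ removed. Then $\rho^{\rm out}_h(A)=\bar\rho_h(EA)/\bar\rho_h(E)$, where $E=e^{\beta H}e^{-\beta(H+V^{\rm out})}$. Since $\|V^{\rm out}\|_\infty\le C/\kappa$, property (ii) gives $E=1+\sum_rE_r$. Here $E_r$ is rotation invariant, acts on $\boldsymbol\sigma$ and the last $r$ sites, and has operator norm at most $Ce^{-r}/\kappa$.

For any invariant $A$ with this support, $\bar\rho_h(A)$ is even in $h$. Its second derivative at zero is $\bar\rho_0\big(A;(\sigma^z+S^z)^2\big)$. The term $(\sigma^z)^2$ drops out, because invariance lets us replace it by the constant $s(s+1)/3$. What remains is $O(\kappa r^2)\|A\|_\infty$. For $A=K_L$ it equals $\frac43s(s+1)\chi_{\rm edge}+O(1)$. Consequently,

$$q'(0)=(\partial_\varphi\vartheta)\sin\vartheta\,\Big[\frac{16}3U\chi_{\rm edge}\,\kappa^2+O(\kappa)\Big].$$

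By Lemma 1 this is nonzero for large $\kappa$, uniformly in $L$. Equation (12) now gives

$$M(t)\ge c\,h^2t^2\qquad\text{for all }t\text{ and all }|h|\le h_*.\tag{13}$$

## V. Transport at and near $h=0$: superdiffusion

### A. Decomposition of the current and upper bound

For a vector density $\mathbf A_x$, define $[\mathbf A]^2=\sum_{a,b,x}|\omega_h(A^a_0;A^b_x)|$.

**Proposition 3.** *For every $\epsilon>0$ and all large $\ell$, there is a Hermitian vector operator $\mathbf F_0$ supported in $[-\ell,\ell]$, with $\|\mathbf F_0\|_\infty\le C\ell$, such that for all $|h|\le\ell^{-1/2}$,*

$$\mathbf j_x=\mathcal L\mathbf F_x+\mathbf X_x,\qquad[\mathbf F]\le C\ell^{1+\epsilon},\qquad[\mathbf X]\le C\ell^{-1/2+\epsilon}.\tag{14}$$

*Proof.* We first take $h=0$. Fix a small $\delta>0$, and set $m=\lceil\ell^\delta\rceil$, $\Gamma=\ell^{\delta^2}$ and $r_0=m^2$. Choose sizes and ranges recursively by

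$$\Gamma r_{i-1}\le\kappa_i^2\le2\Gamma r_{i-1},\qquad r_i=\lceil\Gamma m\kappa_i^2\rceil.$$

Stop at the last index $I$ with $r_I\le\ell/2$. The ratio $r_i/r_{i-1}$ is of order $\Gamma^2m$, so $I\le1/\delta$ and $r_I\ge c\ell^{1-2\delta}$. Every $\kappa_i$ exceeds $\ell^\delta$, so negligible errors are smaller than every power of $\ell$.

Let $\Theta$ be the translation, and let $\Lambda_i$ be the map of size $\kappa_i$. Define the commuting averages

$$\mathcal A_i=\prod_{i'\le i}\Big(\frac1m\sum_{0\le m'<m}\Lambda_{i'}^{m'}\Big)\Big(\frac1{r_{i'}}\sum_{0\le x<r_{i'}}\Theta^x\Big),\qquad a_i=\|\mathcal A_ij_0^z\|.$$

Put $Y=\mathcal A_{i-1}^\dagger\mathcal A_{i-1}j^z_0$, so that $\|Y\|\le a_{i-1}$. By (9), up to a negligible error, $Y$ is supported in $[-2r_{i-1},2r_{i-1}]$ and has bounded operator norm.

By unitarity and commutativity, $a_i^2$ is an average of the overlaps $\langle Y,\Lambda_i^{m'}j^z_x\rangle$. Here $m'$ and $x$ are differences of two independent uniform indices. Reversing both signs conjugates the overlap, so we may take $m'\ge0$. There are three cases.

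1. If $|x|>3r_{i-1}$, the overlap is at most $Cm^5\kappa_i^{-2}a_{i-1}$ plus a negligible term. This is Lemma 3 for $x>0$, and mixing for $x<0$.
2. If $|x|\le3r_{i-1}$ and $m'\ge m_0$, it is at most $C\ell^{-3}$. This is Lemma 4 with $\alpha=\delta^2/2$ and $p=3/\delta$.
3. The remaining pairs have total weight at most $Cr_{i-1}/(mr_i)$. Their overlaps are at most $a_{i-1}^2$.

Hence

$$a_i^2\le\frac{Cr_{i-1}}{mr_i}\,a_{i-1}^2+\frac{Cm^5}{\kappa_i^2}\,a_{i-1}+\ell^{-2}.$$

In terms of $y_i=r_ia_i$, this reads $y_i^2\le C\Gamma^2y_{i-1}^2+Cm^7\Gamma^3y_{i-1}+1$. It follows that $y_i\le C\Gamma(y_{i-1}+m^8)$. After at most $1/\delta$ steps we have $y_I\le C\ell^{9\delta}$, and so $a_I\le C\ell^{-1+11\delta}$.

Next use (10) and $\mathbf j_x-\mathbf j_0=-\mathcal L\sum_{y=1}^x\mathbf S_y$. Telescoping each product in $\mathcal A_I$ gives $\mathbf j_0-\mathcal A_I\mathbf j_0=\mathcal L\mathbf F'$, with

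$$\|\mathbf F'\|\le C\sum_i(m\kappa_i+\sqrt{r_i})\le C\ell^{1/2+\delta}.$$

Truncating every circuit by (9) gives a local vector $\mathbf F_0$ with the stated support and operator norm. The difference $\Delta=\mathbf F'-\mathbf F_0$ is negligible. So is $\mathcal L\Delta$, because $\|\mathcal L\Delta\|^2\le\|\Delta\|\,\|\mathcal L^2\Delta\|$. Here $\mathcal L^2\mathbf F'=(1-\mathcal A_I)\mathcal L\mathbf j_0$ is bounded, and $\mathcal L^2\mathbf F_0$ is polynomially bounded.

Both $\mathbf F_0$ and $\mathbf X_0$ have range $O(\ell)$ and polynomially bounded operator norm. For $h^2\ell\le1$, apply (5) to their squares with $\lambda=\ell^\delta$ and large $q$. Their mean squares grow by at most a factor $C\ell^\delta$, up to an arbitrarily small power of $\ell$. By mixing, only $O(\ell)$ translates contribute to $[\mathbf F]^2$ and $[\mathbf X]^2$. Taking $12\delta\le\epsilon$ proves (14). ∎

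Inserting (14) into (2) gives, for all $t$ and $|h|\le\ell^{-1/2}$,

$$\sqrt{M(t)}\le C\ell^\epsilon\big(\ell+t\,\ell^{-1/2}\big).\tag{15}$$

The choice $\ell=\min(t^{2/3},h^{-2})$ proves the upper bounds in (3) and (4), after renaming $\epsilon$. [If this $\ell$ is too small for Proposition 3, the trivial bound $M\le Ct^2$ suffices.]

### B. Yangian charge and lower bound

On the open chain, the Yangian generator of Uglov and Korepin [13] is

$$\mathbf Y=\sum_x\mathbf j_x+U\sum_{x<y}\mathbf S_x\times\mathbf S_y,\qquad\mathcal L\mathbf Y=2(\mathbf S_1-\mathbf S_L).\tag{16}$$

The boundary term is the one-body commutator $i[\sum k_x,\sum\mathbf j_x]$. By rotation invariance, $k_x$ commutes with all of the double sum except $\mathbf S_x\times\mathbf S_{x+1}$. The terms proportional to $U$ then cancel by the two-site identity

$$[P_x+P_{x+1},\mathbf j_x]=2[k_x,\mathbf S_x\times\mathbf S_{x+1}].\tag{17}$$

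Since $J=\mathcal L\sum_xxS^z_x$, equation (16) shows that the zero-field overlap of $Y^z$ with $J$ is $2L\chi_{\rm edge}+O(1)$.

As in Prosen's bound [9], we cut off the quadratic charge at a distance $R$. Let $v(d)=\operatorname{sgn}(d)f(|d|/R)$, where $f$ is smooth, equals 1 on $[0,1]$, and vanishes beyond 2. On the infinite chain, set

$$Z_0=J+U\sum_{x<y}v(y-x)\,(\mathbf S_x\times\mathbf S_y)^z.$$

The transverse spins, $j^z$ and $(\mathbf S_x\times\mathbf S_y)^z$ all have zero mean in $\omega_h$. Mixing therefore gives $\|Z_0\|_e^2\le CR$. It also makes the sum defining $\langle Z_0,J\rangle_e$ converge absolutely, uniformly in $R$ and $h$, and likewise on open chains. As $R\to\infty$ and $h\to0$, Lemma 1 gives

$$\langle Z_0,J\rangle_e\to2\lim_{L\to\infty}\chi_{\rm edge}>0.\tag{18}$$

Let $u(d)=v(d+1)-v(d)$ for $d\ne0,-1$, and $u(0)=u(-1)=0$. Define

$$\mathcal Q(\mathbf A,\mathbf B)=U\sum_{x,y}u(y-x)\,(\mathbf A_x\times\mathbf B_y)^z.$$

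By (17), $\mathcal LZ_0=\mathcal Q(\mathbf S,\mathbf j)$. We now use Proposition 3 to replace $\mathbf j$ by the much smaller $\mathbf X$. Take

$$\ell=t^{2/3},\qquad R=\ell^{1+6\epsilon},\qquad|h|\le t^{-1/3}.$$

Write $\nabla\mathbf F_x=\mathbf F_x-\mathbf F_{x-1}$ and define

$$Z=Z_0-\mathcal Q(\mathbf S,\mathbf F)-\tfrac12\mathcal Q(\nabla\mathbf F,\mathbf F).$$

The kernel $u$ vanishes for $|d|<R-1$, so the two factors in each term commute. It also satisfies $u(d)=u(-1-d)$, which gives $\mathcal Q(\nabla\mathbf A,\mathbf B)=\mathcal Q(\nabla\mathbf B,\mathbf A)$. Using $\mathcal L\mathbf S=-\nabla\mathbf j$, we find

$$\mathcal LZ=\mathcal Q(\mathbf S,\mathbf X)+\mathcal Q(\nabla\mathbf X,\mathbf F)=\mathcal Q(\mathbf S+\nabla\mathbf F,\mathbf X).\tag{19}$$

To estimate $\mathcal Q$, treat $y>x$ and $y<x$ separately, and divide the sum over $x$ into blocks of length $R/4$. In each block the two factors are centered and at least $R/2$ apart, so the state factorizes. Each block is correlated with only a bounded number of others. Up to negligible errors, this gives $\|\mathcal Q(\mathbf A,\mathbf B)\|_e^2\le C[\mathbf A]^2[\mathbf B]^2\sum_du(d)^2$. With a summation by parts for the gradient,

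$$\|\mathcal Q(\mathbf A,\mathbf B)\|_e\le CR^{-1/2}[\mathbf A][\mathbf B],\qquad\|\mathcal Q(\nabla\mathbf A,\mathbf B)\|_e\le CR^{-3/2}[\mathbf A][\mathbf B].$$

Equations (14) and (19) then yield

$$\|Z\|_e\le CR^{1/2},\qquad\|\mathcal LZ\|_e\le C\ell^{-1/2+\epsilon}R^{-1/2}.\tag{20}$$

The overlap of $Z-Z_0$ with $J$ is negligible, since a bond current can be close to only one of the two centered factors. So $|\langle Z,J\rangle_e|\ge c$ by (18).

As in Ref. [11], we integrate the time derivative of $\langle Z(t),\int_0^tJ(t')dt'\rangle_e$. This gives

$$\|Z\|_e\sqrt{M(t)}\ge t\Big(|\langle Z,J\rangle_e|-\|\mathcal LZ\|_e\sup_{t'\le t}\sqrt{M(t')}\Big).$$

By (15) and (20), the subtracted term is $O(\ell^{1/2+2\epsilon}R^{-1/2})=O(\ell^{-\epsilon})$. For large $t$ and $|h|\le t^{-1/3}$, we conclude that

$$M(t)\ge c\,t^2/R=c\,t^{4/3-4\epsilon}.$$

In this range $h^2t^2\le t^{4/3}$. For $|h|>t^{-1/3}$ the term $h^2t^2$ dominates, and (13) applies. This completes the proof of the theorem. ∎

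## VI. Concluding remarks

We have proved that the Hubbard chain has $z=3/2$ along both of its high-symmetry lines, for either sign of the interaction and at every nonzero temperature. Weak symmetry breaking restores ballistic transport with crossover exponent 3. The scales in the proof are those of the kinetic theory of Refs. [3,6]. The largest auxiliary spin has size $s\approx\min(t^{1/3},1/|h|)$, and its memory length $s^2$ matches the distance over which the spin of a long string is screened.

We close with two remarks. First, the theorem determines exponents only. It does not resolve the predicted logarithm in the Drude weight, and its constants are not uniform at low temperature or at weak or strong coupling. Second, it does not decide whether the scaling function is that of the Kardar–Parisi–Zhang class, a question that remains open for the Heisenberg chain as well [11,21]. The overlap (18) suggests that the spreading length is $(\lambda t)^{2/3}$ with $\lambda\propto\chi_{\rm edge}/(|U|\chi^{3/2})$. We leave this as a conjecture.

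## Appendix A: Commutativity of the circuits

We first consider finitely many electrons on the infinite line.

**One electron.** Let $\psi_x$ and $\psi_x'$ be the incoming and outgoing amplitudes, and let $m_x$ be the amplitude on site $x$ after $G_x$. With $K=2\boldsymbol\sigma\cdot\mathbf S+\frac12$ and $G=e^{i\varphi K/\kappa}$,

$$\psi_x'=\cos\vartheta\,m_x-i\sin\vartheta\,\psi_{x+1},\qquad m_{x+1}=G\,(\cos\vartheta\,\psi_{x+1}-i\sin\vartheta\,m_x).$$

On a plane wave $e^{ipx}$ the circuit therefore acts as

$$e^{ip}\,\frac{G-ie^{ip}\sin\vartheta}{e^{ip}+iG\sin\vartheta}\ \propto\ 2\sin p+\lambda-iUK,\qquad\lambda=\frac{(1+\sin^2\vartheta)\cos\varphi}{\sin\vartheta}.$$

The proportionality follows from (6) by comparing the two channels $K=\pm\kappa$. The right side is the rational $SU(2)$ Lax operator.

For two circuits $W^{(1)},W^{(2)}$ there is consequently an invertible matrix $\mathcal R$ on the two auxiliary spins [22] such that

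$$\Delta=\mathcal RW^{(1)}W^{(2)}-W^{(2)}W^{(1)}\mathcal R$$

vanishes on one-electron states. The matrix $\mathcal R$ is rational in $\lambda_1-\lambda_2$ and tends to 1 at infinity.

**Many electrons.** Put $\varphi_1=u$ and $\varphi_2=bu$ with generic $b$, and expand $\Delta=\sum_nu^n\Delta_n$ as a formal series. Each $\Delta_n$ moves electrons by at most $n$ sites. It commutes with $H$ by Proposition 1, since the boundary terms vanish on empty sites.

Suppose that $\Delta=0$ for fewer than $N$ electrons, with $N\ge2$. Take an $N$-electron configuration with a gap of at least $2n+2$ empty sites. To order $u^n$, each circuit factorizes into a left and a right part. The left part of either circuit commutes with the right part of the other. The induction hypothesis, applied to each side, shows that $\Delta_n$ annihilates the configuration.

The range of $\Delta_n$ on finitely supported vectors is thus $H$-invariant, and involves only configurations of bounded diameter. But $H$ increases the maximal diameter of any nonzero finitely supported vector. To see this, take the rightmost interval of maximal diameter that occurs, and move one electron from its right end outward. This map is injective, and no other term reaches the enlarged interval. Hence $\Delta_n=0$.

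**Local observables.** Define $\Lambda_i^{[a]}A$ by conjugating $A$ with circuit $i$ started at $a$, tracing out its auxiliary spin, and taking site $a$ to be empty. The matrix $\mathcal R$ drops out of the trace, so $\Delta=0$ implies

$$\Lambda_1^{[a]}\Lambda_2^{[a-1]}A=\Lambda_2^{[a]}\Lambda_1^{[a-1]}A.$$

Both sides contain finitely many gates and are real analytic in $(\varphi_1,\varphi_2)$. The identity therefore holds for all angles.

By (9), $\Lambda_i^{[a]}A\to\Lambda_iA$ as $a\to-\infty$. The maps $\Lambda_i^{[a]}$ are uniformly bounded on $\mathcal H$, by the Schwarz inequality for completely positive maps, property (ii) and Proposition 1. Taking the limit gives $\Lambda_1\Lambda_2=\Lambda_2\Lambda_1$. ∎

## Appendix B: Expansions at large auxiliary spin

In the remaining appendices $h=0$, $\varphi=\pm\pi/3$ and $g=\lceil\log^2\kappa\rceil$. Errors in operator identities are measured in operator norm.

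A *polynomial* is a sum $Q=\sum_if_i(\mathbf n)A_i$ of bounded degree, where the $A_i$ act on a bounded number of sites. The components of $\mathbf n$ commute up to $O(1/\kappa)$. The symmetrized harmonic polynomials are orthogonal under the trace, and their norms converge to those on the unit sphere. In this basis $\|A_i\|_\infty\le C\|Q\|_\infty$.

Let $Q$ be a bounded polynomial on sites $\ge x$. Since $B_{x-1}=1+O(1/\kappa)$,

$$Q(x)=(G_x^\dagger QG_x)(x-1)+\kappa^{-1}Q'(x-1),\tag{B1}$$

with $Q'$ a bounded polynomial on sites $\ge x-1$. The first term does not involve site $x-1$. Iterating on $Q'$ gives, for any fixed $N$,

$$Q(x)=\sum_{d=1}^N\kappa^{1-d}\sum_if_{d,i}(x-d)\,A_{d,i}+O(\kappa^{-N}).\tag{B2}$$

Here $f(y)$ means $f(\mathbf n)$ in frame $y$, and the $A_{d,i}$ are bounded inputs on sites $>x-d$.

From $G_x=1-P_x+\cos\varphi\,P_x+i\sin\varphi\,K_x/\kappa$ one finds

$$G_x^\dagger\mathbf nG_x=\mathbf n+\frac{2\sin\varphi}\kappa\big(\sin\varphi\,\mathbf S_x^\perp+\cos\varphi\,\mathbf n\times\mathbf S_x\big)+O(\kappa^{-2}),\tag{B3}$$

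where $\mathbf S^\perp=\mathbf S-\mathbf n(\mathbf n\cdot\mathbf S)$. So $f(x)-f(x-1)$ is $O(1/\kappa)$, and its leading term is linear in $\mathbf S_x$.

To leading order, the gates on the support of a local observable rotate it rigidly about $\mathbf n$. For a vector $\mathbf A$ whose support begins at $x$,

$$W^\dagger\mathbf AW=\mathsf R(x-1)\mathbf A+O(1/\kappa),\tag{B4}$$

where $\mathsf R(\mathbf n)$ is the rotation through $2\pi/3$, written in harmonic polynomials. Its constant term is $(1+2\cos2\varphi)/3=0$. By rotation invariance, $\omega(f(y))$ is the normalized trace of $f(\mathbf n)$. Hence

$$\omega(\mathsf R(y))=0.\tag{B5}$$

## Appendix C: Loss of memory

Classically, $\mathbf n$ is moved by random Möbius maps, whose products contract [23]. We prove an operator version of this contraction.

### 1. A two-sided recursion

We may take $Y$ Hermitian, with $\|Y\|_\infty\le1$. Adjoin a spin $\frac12$ with Pauli matrices $\boldsymbol\tau$. Let $\Pi_\pm=\frac12[1\pm(\mathbf n\cdot\boldsymbol\tau+\frac1{2\kappa})]$ be the projectors onto total spin $s\pm\frac12$, and set

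$$Z_x=\Pi_+(x)\,Y\,\Pi_-(x).$$

Then $[\mathbf n(x)\cdot\boldsymbol\tau,Y]=2(Z_x-Z_x^\dagger)$.

Consider the rational Yang–Baxter equation [22] at the point where the Lax operator of $\boldsymbol\sigma$ and $\boldsymbol\tau$ is proportional to $\Pi_+$. It reads

$$t_x\Pi_+G_x=G_x\Pi_+t_x,\qquad t_x=1+\zeta\,\boldsymbol\tau\cdot\mathbf S_x,\qquad\zeta=\frac1{\kappa+\frac12+i\kappa\cot\varphi}.$$

This is trivially true when $P_x=0$. It implies $\Pi_+t_xG_x^\dagger\Pi_-G_x=0$.

We express this relation in terms of inputs. Conjugation by $B_{x-1}$ replaces $\mathbf S_x$ by $\mathbf S_x-\vartheta\mathbf j_{x-1}+O(\kappa^{-2})$. The preceding gate gives

$$G_{x-1}^\dagger\mathbf j_{x-1}G_{x-1}=\cos\varphi\,\mathbf j_{x-1}+\sin\varphi\big(\tfrac12\mathbf n\,k_{x-1}-\mathbf n\times\mathbf j_{x-1}\big)+O(1/\kappa).$$

Between $\Pi_+$ and $\Pi_-$, to leading order, $\boldsymbol\tau\cdot\mathbf n$ vanishes and $\boldsymbol\tau\cdot(\mathbf n\times\mathbf j)$ becomes $-i\boldsymbol\tau\cdot\mathbf j$. So the input operator

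$$T_x=1+\zeta\,\boldsymbol\tau\cdot\big(\mathbf S_x-\vartheta e^{i\varphi}\mathbf j_{x-1}\big)$$

satisfies

$$e_x:=\Pi_+(x-1)T_x\Pi_-(x)=O(\kappa^{-3}),\qquad e_x':=\Pi_+(x)T_x^{-1}\Pi_-(x-1)=O(\kappa^{-3}).$$

The second estimate follows from the first by inserting $\Pi_+(x)+\Pi_-(x)$ into $\Pi_+(x-1)T_xT_x^{-1}\Pi_-(x-1)=0$. Both errors are polynomials in frame $x-2$.

Define

$$\mathsf L_x=\Pi_+(x)T_x^{-1}\Pi_+(x-1),\qquad\mathsf M_x=\Pi_-(x-1)T_x\Pi_-(x).$$

For $x\ge a+2$, $T_x$ commutes with $Y$. Hence $Z_x=(\mathsf L_x+e_x')Y(\mathsf M_x+e_x)$. The terms containing $e_x$ or $e_x'$ sum to zero when $Y=1$, so

$$Z_x=\mathsf L_xZ_{x-1}\mathsf M_x+\mathsf L_x[Y,e_x]+e_x'[Y,\mathsf M_x+e_x].$$

Call $Z_x$ and $Z_x^\dagger$ type I. Call $[Q(x),Y]$ type II when $Q$ is a matrix unit on site $x$. The Leibniz rule and (B1) give

$$\begin{aligned}Z_x&=\mathsf L_xZ_{x-1}\mathsf M_x+\kappa^{-3}\{\text{I or II at }x-2\},\\ \text{II at }x&=\{\text{I at }x-1\}+\kappa^{-1}\{\text{I or II at }x-1\}.\end{aligned}\tag{C1}$$

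Braces denote a bounded number of such objects, multiplied on both sides by bounded operators. In the indicated frame, these operators act only on $\boldsymbol\tau$, $\boldsymbol\sigma$, and the sites from that index to $x$. We call the step $\mathsf L_xZ_{x-1}\mathsf M_x$ *regular*.

### 2. Decay of the regular factors

Let the vector $\Omega$ represent $\omega$ in the last frame $b$. Apply the right-hand factors generated by (C1) to $\Omega$, in order of decreasing $x$. During a run of regular steps, write $\psi_x=\mathsf M_x\psi_{x+1}$.

Seen from frame $y$, the vector $\psi_{y+1}$ is obtained from $\Omega$ by an operator on $\boldsymbol\tau$, $\boldsymbol\sigma$ and sites $\ge y-1$. By the operator-order form of (i), observables at distance $g$ to the left may be replaced by their $\omega$-averages. The error is negligible *relative to* $\|\psi_{y+1}\|^2$.

Put $\zeta_1=\operatorname{Re}\zeta=\kappa^{-1}\sin^2\varphi+O(\kappa^{-2})$. Up to a relative error $O(\kappa^{-3})$, the change $\|\psi_x\|^2-\|\psi_{x+1}\|^2$ is the expectation in $\psi_{x+1}$ of

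$$T_x^\dagger T_x-1=2\zeta_1\,\boldsymbol\tau\cdot\mathbf S_x^{\rm in}+\tfrac34|\zeta|^2P_x+\kappa^{-2}(\text{centered})+O(\kappa^{-3}).\tag{C2}$$

Here $\mathbf S^{\rm in}_x$ is the input spin. "Centered" denotes a bounded polynomial whose electron coefficients lie near $x$ and have zero mean. We evaluate (C2) in frame $y=x+2g$.

First, in that frame,

$$\Pi_\pm(x)\,\boldsymbol\tau\cdot\mathbf S^{\rm in}_x\,\Pi_\pm(x)=\pm\Pi_\pm(x)\big[\mathbf n(x)\cdot\mathbf S_x+\zeta_1P_x+\kappa^{-1}(\text{centered})\big]\Pi_\pm(x)+O(\kappa^{-2}).\tag{C3}$$

To check this, consider $G_x$ alone. It rotates the spin about $\mathbf n$, which gives the leading term. The part of the correction that is not linear in $\mathbf S_x$ is $P_x$ times an invariant operator on the irreducible range of $\Pi_\pm$. That operator is a number. Taking the trace and using (B3) gives $2\kappa^{-1}\sin^2\varphi\,(\mathbf S^\perp_x)^2=\zeta_1P_x$ to this order. The gates $B_{x-1}$ and $B_x$ add $\vartheta$ times the difference of two rotated bond currents. These are translates of one another, so the difference is centered.

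Second, write $\psi_{x+1}=\mathsf M\psi_{y+1}$, with $\mathsf M=\mathsf M_{x+1}\cdots\mathsf M_y$. To first order, on the range of $\Pi_-$,

$$\mathsf M^\dagger\mathsf M=1-2\zeta_1\sum_{x<x'\le y}\mathbf n\cdot\mathbf S_{x'},\qquad\mathbf n(x)=\mathbf n+2\zeta_1\sum_{x<x'\le y}\big(\mathbf S_{x'}^\perp-\cot\varphi\,\mathbf n\times\mathbf S_{x'}\big).$$

The second relation is (B3) with $\varphi\to-\varphi$.

We can now average over the electron operators. Terms with $x'>x+g$ are negligible, because $\mathbf S_x$ is then isolated. All other terms lie far to the left of $y$. Let $C_+=\sum_{d>0}C(d,0)$. The average of $\mathbf n(x)\cdot\mathbf S_x$ is $4\zeta_1C_+-2\zeta_1C_+$.

Using $\chi=\frac14\omega(P)+2C_+$, the relative change of $\|\psi\|^2$ per step is therefore

$$-2\zeta_1\big[2\zeta_1C_++\zeta_1\omega(P)\big]+\tfrac34|\zeta|^2\omega(P)=-2\zeta_1^2\chi-\tfrac34\operatorname{Re}(\zeta^2)\,\omega(P),$$

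with error $O(g^C\kappa^{-3})$.

For the factors $\mathsf L_x^\dagger$, replace $\Pi_-$ by $\Pi_+$ and (C2) by

$$T_x^{-1}(T_x^{-1})^\dagger-1=-2\zeta_1\,\boldsymbol\tau\cdot\mathbf S^{\rm in}_x+\tfrac34\big(|\zeta|^2+2\operatorname{Re}\zeta^2\big)P_x+\kappa^{-2}(\text{centered})+O(\kappa^{-3}).$$

The same calculation gives $-2\zeta_1^2\chi+\frac34\operatorname{Re}(\zeta^2)\,\omega(P)$.

The two rates add to $-4\zeta_1^2\chi$, which is at most $-c/\kappa^2$ by Lemma 1. The first $2g$ steps of a run cost only a factor $(1+C/\kappa)^{2g}$. So a run of $d$ regular steps multiplies the product of the left and right norms by at most $Ce^{-cd/\kappa^2}$. For $Z^\dagger$ the two factors exchange roles, with the same result.

### 3. Summation

Let $E=[Q(x),Y]$, where $Q$ is a component of $\mathbf n$ or a matrix unit on site $x$. Iterating (C1) to the left end gives $E=\sum_\pi A_\pi E_\pi B_\pi$, with each $E_\pi$ bounded in operator norm.

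Both $Q(x)$ and $Y$ are local in a frame where $\rho$ is the Gibbs state of a local Hamiltonian. So (ii) gives $\|\rho^{1/2}E^\dagger\rho^{-1/2}\|_\infty\le C$. By Hölder's inequality,

$$\rho(E^\dagger E)\le C\sum_\pi\rho(A_\pi A_\pi^\dagger)^{1/2}\,\rho(B_\pi^\dagger B_\pi)^{1/2}\le C\sum_\pi\|A_\pi^\dagger\Omega\|\,\|B_\pi\Omega\|.$$

By (C1), an interruption of length $d$ between two regular runs has total weight at most $C^d\kappa^{-3-\max(d-3,0)}$. These weights sum to $O(\kappa^{-3})$. Summing over the positions of the interruptions gives

$$\|E\|^2\le Ce^{-c(x-a)/\kappa^2}(1+C\kappa^{-3})^{x-a}\le Ce^{-c'(x-a)/\kappa^2}.$$

A general memory operator is a superposition of products of a matrix unit and a rotation $e^{i\boldsymbol\theta\cdot\boldsymbol\sigma}$, with total weight at most $\kappa^C\|Q\|_\infty$. Apply the Leibniz rule and Duhamel's formula. Right multiplication by a memory operator is bounded, by (ii) in frame $x$. This proves Lemma 2. ∎

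## Appendix D: Decorrelation of the current

### 1. Proof of Lemma 3

We may assume $w^5\le\kappa^2$, since otherwise the bound is trivial. Let $y=-4w$, and let $W_I$ be the circuit on $I=[y+1,-y]$. This interval is symmetric about the bond $(0,1)$.

We first show that the electron average of the transformed current has no term of order $1/\kappa$:

$$\omega_{\rm el}\big(W_I^\dagger\mathbf j_0W_I\big)=O(w^4/\kappa^2).\tag{D1}$$

The operators $k_x$, $\mathbf j_x$ and $\mathbf S_x\times\mathbf S_{x'}$ are Hermitian and even under time reversal. The commutator of any two of them therefore has zero mean.

At first order, the gates $B_x$ contribute commutators of $\mathsf R\mathbf j_0$ with $k_x$ and $\mathbf n\cdot\mathbf j_x$. They can thus be dropped. This leaves the ordered product $G_I$ of the gates $G_x$. For two distinct sites,

$$G_xG_{x'}=G_{x'}G_x\Big(1-\frac{4i\sin^2\varphi}\kappa\,\mathbf n\cdot(\mathbf S_x\times\mathbf S_{x'})\Big)+O(\kappa^{-2}).$$

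Reversing the order in $G_I$ therefore changes $G_I^\dagger\mathbf j_0G_I$ by commutators of zero mean, up to $O(w^4/\kappa^2)$. On the other hand, reflection shows that reversing the order changes the sign of the mean. This proves (D1).

By (B2)–(B4),

$$W^\dagger\mathbf j_0W=\mathsf R(y)\mathbf j_0+\kappa^{-1}\sum_if_i(y)A_i+O(w^2/\kappa^2).\tag{D2}$$

There are $O(w)$ terms. Each $A_i$ either lies near the origin or has the form $S^a_xj^b_0$ with $y<x<0$. Omitting the gate $B_y$ changes only the error term, so (D1) gives $\sum_if_i\,\omega(A_i)=O(w^4/\kappa)$.

Let $\mathcal W_m$ be conjugation by $m$ circuits, each with its own auxiliary spin. It is a homomorphism, and it converges to $\Lambda^m$ as the starting points recede. Let $\mathfrak B_x$ be the algebra of the auxiliary spins and the sites $\le x$. Then $\mathcal W_m\mathfrak B_x\subset\mathfrak B_{x+m}$.

Suppose that $A$ acts on a bounded number of sites of $I$. Each circuit multiplies the spin multiplets in $A$ by rotation matrices that depend on $\mathbf n(y)$, with error $O(w/\kappa)$. These matrices have norm $1+O(1/\kappa)$ and preserve $\omega(A)$. Hence, if $Y'\in\mathfrak B_x$ with $x\ge-3w$, and $A$ lies at least $g$ to the right of $x$, mixing gives

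$$\langle Y',\mathcal W_{m'}A\rangle=\langle Y',1\rangle\,\omega(A)+O(w^2/\kappa)\|Y'\|\qquad(m'\le m).\tag{D3}$$

Let $\gamma_{m'}$ be the supremum of $|\sum_a\langle Y^a,\mathcal W_{m'}j_0^a\rangle|$ over triples in $\mathfrak B_{-3w}$ with $\sum_a\|Y^a\|^2\le1$. Apply $\mathcal W_{m'-1}$ to (D2). Absorb the images of $\mathsf R(y)$ and $f_i(y)$ into $Y^a$ by left multiplication.

The first term contributes at most $(1+C/\kappa)\gamma_{m'-1}$. For the other terms use (D3). When $A_i=S_x^aj_0^b$ with $x<-2w$, first absorb the image of $S^a_x$ as well. By (D1), these terms total $O(w^4/\kappa^2)$. Thus

$$\gamma_{m'}\le(1+C/\kappa)\gamma_{m'-1}+Cw^4/\kappa^2.$$

Since $\gamma_0$ is negligible and $m\le\min(w,\kappa)$, we get $\gamma_m\le Cw^5/\kappa^2$. ∎

### 2. Proof of Lemma 4

Put $\eta=\kappa^{-\alpha}$, so that $r=\kappa^2\eta^2$ and $1/\kappa\le\eta^2$. The sign $\lesssim$ hides powers of $g$.

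A *letter* is an input observable of zero mean, with bounded norm and support of bounded length. An operator *has order $p$* if it is a finite sum of terms

$$\eta^q\kappa^{-k}\sum_{x_1,\dots,x_k\in[-3r,r]}u(x_1,\dots,x_k)\,A_{1,x_1}\cdots A_{k,x_k},\qquad q+k\ge p,\quad|u|\lesssim1,\tag{D4}$$

where $A_{i,x}$ is a letter located at $x$. The number of terms and the lengths $k$ are bounded independently of $\kappa$.

Such an operator has norm $\lesssim\eta^p$. Indeed, by mixing, a product of $2k$ letters has negligible mean unless each letter lies within $g$ of another. There are $\lesssim r^k$ such arrangements.

We show that each application of $\Lambda$ raises the order by one, as far as the test operators can detect.

*Step 1: expansion of the auxiliary spin.* Fix a cut $y\ge-3r$. By (B2) and (B3), up to an arbitrarily high power of $1/\kappa$, the increment $f(x)-f(x-1)$ is a finite sum of terms $b_xf'(x-d)$. Here $d$ is bounded. The factor $b_x$ is either $\kappa^{-1}$ times a letter on sites $>x-d$, or a constant of size $O(\kappa^{-2})$.

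Sum the increments from $y$ to $x$, and repeat for each $f'$ whose argument still exceeds $y$. After $n$ rounds, the finished terms have the form (D4), multiplied by some $f'(y')$ with $y'$ within a bounded distance of $y$. The only term of order zero is $f(y)$.

The unfinished terms are nested sums

$$\Phi_k(x)=\sum_{x'\le x}b_{x'}\Phi_{k-1}(x'-d),\qquad\Phi_0(x)=f'(x),$$

with $k=n$, each sum having $O(r)$ terms. Let $\phi_k=\sup_x\|\Phi_k(x)\|$ and $\phi_{-1}=1$.

If $b$ is a constant, then $\phi_k\le C\eta^2\phi_{k-1}$. If $b$ is proportional to a letter, replace $\Phi_{k-1}(x'-d)$ by $\Phi_{k-1}(x'-g)$. This costs $C(r/\kappa)(g/\kappa)\phi_{k-2}$. After the replacement, summands more than $g$ apart are orthogonal up to negligible errors. In both cases,

$$\phi_k\lesssim\eta\,\phi_{k-1}+\eta^2\phi_{k-2}.$$

The remainder is therefore $\lesssim\eta^n$, which can be made smaller than any given power of $\kappa$.

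*Step 2: expansion of a transformed vector.* Let $\mathbf Z$ be a vector of order $p$ supported to the right of the cut. Expand the image $W^\dagger AW$ of each of its letters by (B2) and Step 1, and multiply the expansions.

The remainders stay small under this multiplication. Left multiplication by an exact image is bounded. Right multiplication by a truncated expansion costs a fixed power of $\kappa$, by (ii). It therefore suffices to choose the truncation orders successively, from the rightmost letter to the leftmost.

The leading term rotates all letters about $\mathbf n(y)$. It equals $\mathsf R(y)\mathbf Z$, up to a reordering of the components of $\mathbf n$, which costs $1/\kappa$. Every other term has order at least $p+1$, for one of three reasons:

- it contains an additional letter, with its factor $1/\kappa$;
- it contains an additional factor $1/\kappa$ or $\eta^2$;
- one of its letters has been replaced by a constant $O(1/\kappa)$, and the sum over that position gives $r/\kappa^2=\eta^2$.

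These terms still contain factors $f'(y')$.

*Step 3: averaging at the cut.* Place $y$ a sufficiently large multiple of $g$ to the left of both $-2r$ and the support of $\mathbf Z$. Test against a local $Y$ on sites $\ge-2r$. The leading term is negligible, by mixing and (B5).

In each remaining product, find the first gap of length $g$ between letters to the right of $y$. Since the number of letters is bounded, it occurs within $O(g)$ sites. By mixing, everything to its left, including all factors $f'(y')$, can be replaced by its mean. Each letter removed in this way leaves a factor $O(g/\kappa)\lesssim\eta$, so the order does not decrease.

We obtain $\mathbf Z'$ of order $p+1$ such that, for any prescribed $N$,

$$|\langle Y,\Lambda\mathbf Z-\mathbf Z'\rangle|\le C\kappa^{-N}\|Y\|_\infty.\tag{D5}$$

Averaging over spin rotations makes $\mathbf Z'$ a vector, and preserves both its order and (D5).

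*Step 4: iteration.* The vector $\mathbf j_0/\kappa$ has order 1. Apply (D5) $m_0$ times. Each step moves the cut by $O(g)$, so all supports remain in $[-3r,r]$.

Earlier errors are tested against $\Lambda^{-1}Y$. This is a limit of local operators of norm at most $\|Y\|_\infty$, whose supports begin at most one site further left than that of $Y$. For $Y$ on sites $\ge-2r+m_0$, we therefore get

$$|\langle Y,\Lambda^{m_0}j^z_0\rangle|\lesssim\kappa\big(\eta^{m_0+1}+\kappa^{-N}\big)\|Y\|_\infty.$$

For large $m_0$ and $N$ this is below any prescribed power of $\kappa$. For $m_0\le m\le r/2$ and $Y$ on sites $\ge-r$, apply the same bound to $\Lambda^{-(m-m_0)}Y$. ∎

## References

[1] F. H. L. Essler, H. Frahm, F. Göhmann, A. Klümper, and V. E. Korepin, *The One-Dimensional Hubbard Model* (Cambridge, 2005).

[2] M. Žnidarič, Phys. Rev. Lett. **106**, 220601 (2011); M. Ljubotina, M. Žnidarič, and T. Prosen, Nat. Commun. **8**, 16117 (2017).

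[3] S. Gopalakrishnan and R. Vasseur, Phys. Rev. Lett. **122**, 127202 (2019); E. Ilievski, J. De Nardis, S. Gopalakrishnan, R. Vasseur, and B. Ware, Phys. Rev. X **11**, 031023 (2021).

[4] A. Scheie *et al.*, Nat. Phys. **17**, 726 (2021); D. Wei *et al.*, Science **376**, 716 (2022).

[5] E. Ilievski, J. De Nardis, M. Medenjak, and T. Prosen, Phys. Rev. Lett. **121**, 230602 (2018).

[6] M. Fava, B. Ware, S. Gopalakrishnan, R. Vasseur, and S. A. Parameswaran, Phys. Rev. B **102**, 115121 (2020), arXiv:2005.05984.

[7] C. P. Moca, M. A. Werner, A. Valli, T. Prosen, and G. Zaránd, Phys. Rev. B **108**, 235139 (2023).

[8] S. Gopalakrishnan, R. Vasseur, and B. Ware, Proc. Natl. Acad. Sci. USA **116**, 16250 (2019).

[9] T. Prosen, Phys. Rev. E **89**, 012142 (2014).

[10] J. M. P. Carmelo, S. Nemati, and T. Prosen, Nucl. Phys. B **930**, 418 (2018).

[11] K. Takasan, *Microscopic Proof of Spin Transport and Crossover Exponents in the XXZ Chain at Infinite Temperature*, arXiv:2612.51189.

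[12] As cited in Ref. [11]: procrastinine, *Superdiffusion with $z=3/2$ in rational spin chains*, public manuscript; TheorySwampland, *Spin transport moments and a reversible fluctuation flow in the infinite-temperature XXX chain*, public manuscript; S. Cao, X. Yu, and X. Li, Hexagon 2612.10412.

[13] D. B. Uglov and V. E. Korepin, Phys. Lett. A **190**, 238 (1994).

[14] H. Araki, Commun. Math. Phys. **14**, 120 (1969).

[15] A. Bluhm, Á. Capel, and A. Pérez-Hernández, Quantum **6**, 650 (2022); T. Bergamaschi and C.-F. Chen, *Fast mixing of quantum spin chains at all temperatures*, preprint (2025).

[16] M. Aizenman and E. H. Lieb, Phys. Rev. Lett. **65**, 1470 (1990).

[17] B. S. Shastry, Phys. Rev. Lett. **56**, 2453 (1986).

[18] N. Beisert, J. Stat. Mech. (2007) P01017; G. Arutyunov and S. Frolov, Nucl. Phys. B **804**, 90 (2008); V. Popkov and T. Prosen, Phys. Rev. Lett. **114**, 127201 (2015).

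[19] P. Mazur, Physica **43**, 533 (1969); X. Zotos, F. Naef, and P. Prelovšek, Phys. Rev. B **55**, 11029 (1997).

[20] E. Ilievski, M. Medenjak, and T. Prosen, Phys. Rev. Lett. **115**, 120601 (2015); M. Medenjak, C. Karrasch, and T. Prosen, Phys. Rev. Lett. **119**, 080602 (2017).

[21] K. A. Takeuchi *et al.*, Phys. Rev. Lett. **134**, 097104 (2025); J. Kethepalli, A. Urilyon, and J. De Nardis, arXiv:2611.33274.

[22] P. P. Kulish, N. Yu. Reshetikhin, and E. K. Sklyanin, Lett. Math. Phys. **5**, 393 (1981).

[23] H. Furstenberg, Trans. Amer. Math. Soc. **108**, 377 (1963).
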